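\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Dimensionless estimates for the Riesz vector on manifolds with values in UMD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on a complete weighted manifold with non-negative Bakry--Emery curvature, the Riesz vector is bounded on $L^p$ with values in any UMD Banach space. The bound depends only on $p$ and on the UMD constant. This is a common extension of Bakry's scalar theorem and of Pisier's vector-valued theorems for the Lebesgue and Gaussian measures. The core of the proof is an estimate for products of Brownian steps whose noises are correlated, obtained by bounding its best constant by its own logarithm.
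\end{abstract}

\section{Introduction}

This paper concerns dimensionless $L^p$ bounds for the Riesz vector when it acts on functions with values in a Banach space $E$. On $\R^n$ the components of this vector are
\[
R_i=\partial_i(-\Delta)^{-1/2},\qquad i=1,\dots,n.
\]
For $n=1$ this is the Hilbert transform, which is bounded on $L^p(\R;E)$ exactly when $E$ is a UMD space, by Burkholder \cite{Bu} and Bourgain \cite{Bo83}. For scalar functions, bounds independent of $n$ are due to Stein \cite{St83} for the Lebesgue measure and to Meyer \cite{Me} for the Gaussian measure.

These results were soon extended in two directions. Bakry \cite{Ba} kept the functions scalar and allowed any complete weighted manifold of non-negative curvature. Better constants were found in \cite{Li,CD,BO}, and the geometric hypothesis has recently been weakened in \cite{CJLL,CDLY}. Pisier \cite{Pi88} kept the Lebesgue and standard Gaussian measures and allowed any UMD space. He measures the Riesz vector by the norm of $\sum_i g_iR_if$, where the $g_i$ are independent standard Gaussian variables. His theorem is a basic tool of Malliavin calculus in Banach spaces \cite{PV}.

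To our knowledge, it has remained open whether the two extensions hold together. The closest results concern noncommutative $L^p$ spaces. Under a curvature condition and for $p\ge2$, Junge and Mei \cite{JM} bound the square root of the generator by the gradient, which is one of the two inequalities. Junge, Mei and Parcet \cite{JMP} obtain both for semigroups of Fourier multipliers. We prove both inequalities on every complete weighted manifold of non-negative curvature and for every UMD space.

Pisier transfers the Hilbert transform along straight lines or circles, by an identity that is not available on a general manifold. The martingale representations of Gundy--Varopoulos \cite{GV} and X.-D. Li \cite{Li} meet a different obstacle. If $x_{ik}\in E$ is the contribution of the direction $i$ and the scale $k$, they control $\sum g_{ik}x_{ik}$, with a new Gaussian vector at each scale. The Riesz vector requires $\sum\eps_kg_ix_{ik}$, with random signs $\eps_k$ and the same Gaussian vector at all scales. The equivalence of these two sums is Pisier's property $(\alpha)$, which does not follow from UMD. For $n\times n$ matrix units in the Schatten class $S_q$, $q>2$, their norms are of order $n^{1/2+1/q}$ and $n$.

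We therefore work with a process that is not Brownian. It is made of Brownian steps at different scales, and the noises of these steps are correlated with one Gaussian vector. Martingale inequalities for this process give the desired estimate up to an error. The error is a sum of expressions of the same kind, and it decays exponentially in the gap between the scales, while the main term grows linearly in this gap.

\subsection{Bakry--Riesz transforms with values in a Banach space}

Let $M$ be a complete connected Riemannian manifold without boundary and let $\varphi\in C^\infty(M)$. We set
\[
d\mu=e^{-\varphi}d\mathrm{vol},\qquad \Delta_\varphi=\Delta-\nabla\varphi\cdot\nabla,\qquad P_t=e^{t\Delta_\varphi},
\]
and we always assume
\[
\Ric_\varphi=\Ric+\nabla^2\varphi\ge0 .
\]
The measure $\mu$ may be infinite. The Riesz vector $R=d(-\Delta_\varphi)^{-1/2}$ is defined to be zero on the kernel of $\Delta_\varphi$ in $L^2(\mu)$. It is an isometry on the orthogonal complement of this kernel.

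Let $\nu$ be the measure on $TM$ given by $\mu$ on the base and the standard Gaussian measure in each fibre. A function $F(x,v)$ on $TM$ has \emph{degree $0$} if it depends only on $x$, and \emph{degree $1$} if it is linear in $v$. Functions of degree $1$ are the same as $1$-forms. In particular, in any orthonormal frame,
\[
\|df\|_{L^p(\nu;E)}^p=\int_M\E\Big\|\sum_i g_i\,\partial_if(x)\Big\|_E^p\,d\mu(x).
\]

\paragraph{UMD spaces.}
Fix $1<p<\infty$ and a UMD space $E$, regarded as a real space. Let $\beta$ be the least constant such that $\|\sum a_kd_k\|_p\le\beta\|\sum d_k\|_p$ for all $E$-valued martingale differences $d_k$ and all $a_k\in[-1,1]$. \emph{Constants implicit in $\lesssim$ depend only on $p$ and $\beta$.} We write $\eps_k$ for independent random signs. The following facts hold for $(E,p)$ and for $(E^*,p')$, on $\sigma$-finite measure spaces; see \cite[Chapters 4 and 7]{HNVW}.
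\begin{enumerate}[(U1)]
\item Stein's inequality, due in this setting to Bourgain \cite{Bo86}: if the $\sigma$-algebras $\mathcal G_k$ are totally ordered by inclusion, then $\|\sum\eps_k\E(h_k|\mathcal G_k)\|_p\lesssim\|\sum\eps_kh_k\|_p$.
\item Decoupling \cite{Mc}: if $d_k$ and $d'_k$ are martingale differences for one filtration and have the same conditional law given the past, then $\|\sum d'_k\|_p\lesssim\|\sum d_k\|_p$.
\item $K$-convexity: the orthogonal projection onto the span of finitely many independent signs, or independent Gaussian variables, has norm $\lesssim1$ on $L^p(E)$.
\item Finite cotype: $(\sum\|h_k\|_p^q)^{1/q}\lesssim\|\sum\eps_kh_k\|_p$ for some $q=q(p,\beta)\in[2,\infty)$.
\end{enumerate}
We fix one $q$ that serves for both spaces and put $c=1/(4q)$.

\paragraph{Probabilistic setting and notations.}
Let $X_t$ be the diffusion generated by $\Delta_\varphi$. It does not explode, and it solves the It\^o equation $dX_t=\sqrt2\,/\!/_t\,dw_t-\nabla\varphi(X_t)\,dt$. Here $/\!/_t$ is parallel transport and $w_t$ is a Brownian motion in $T_{X_0}M$. The damped transport $\Gamma_t:T_{X_0}M\to T_{X_t}M$ solves the covariant equation $\frac{D}{dt}\Gamma_t=-\Ric_\varphi\Gamma_t$ with $\Gamma_0=1$, so it is a contraction. Put
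\[
\xi_t=\frac1{\sqrt t}\int_0^t\Gamma_r^*\,/\!/_r\,dw_r,\qquad \Sigma_t=\frac1t\int_0^t\Gamma_r^*\Gamma_r\,dr\le1 .
\]
Let $\vec P_t$ be the semigroup of the weighted Hodge Laplacian on $1$-forms. For smooth compactly supported $f$ and $\omega$ we have the classical formulas \cite{Ba,Bi,EL,Wa}
\begin{equation}\label{classical}
\vec P_t\omega(x,v)=\E_x\,\omega(X_t,\Gamma_tv),\qquad dP_tf=\vec P_t\,df,\qquad \E_x[f(X_t)\xi_t]=\sqrt{2t}\,\nabla P_tf(x).
\end{equation}
The last one is Bismut's formula.

When $X_0$ has distribution $\mu$, the reversed path $(X_{t-r})_{0\le r\le t}$ has the same distribution as the path. We write $\bar\Gamma_t,\bar\xi_t,\bar\Sigma_t$ for the functionals above evaluated on the reversed path. Reversal inverts parallel transport and $\Ric_\varphi$ is symmetric, so $\bar\Gamma_t=\Gamma_t^*$.

\paragraph{Directed steps.}
Let $\K$ be a finite dimensional Euclidean space. We consider pairs $(x,V)$, where $V:\K\to T_xM$ is linear, with the measure $\nu_\K$ under which $x$ has distribution $\mu$ and $V$ is standard Gaussian. Brackets $\langle\cdot,\cdot\rangle$ between functions denote integration of the duality between $E$ and $E^*$. For $u\in\K$ and a function $F$ on $TM$ we set
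\[
F^u(x,V)=F(x,V(u)).
\]

Fix $t>0$ and a unit vector $e\in\K$, and complete $e$ to an orthonormal basis. Run the diffusion from $\mu$ up to time $t$, and put $x=X_0$, $x'=X_t$. Given the path, choose the following independently:
\begin{itemize}
\item $V(e)$ Gaussian with mean $\xi_t$ and covariance $1-\Sigma_t$;
\item $V'(e)$ Gaussian with mean $-\bar\xi_t$ and covariance $1-\bar\Sigma_t$;
\item for each other basis vector $z$, a jointly Gaussian pair $(V(z),V'(z))$ with standard marginals and $\E(V'(z)\,|\,V(z))=\Gamma_tV(z)$.
\end{itemize}
The \emph{step of duration $t$ and direction $e$} is the operator
\[
S(t,e)\Phi(x,V)=\E\big(\Phi(x',V')\,\big|\,x,V\big).
\]
The \emph{free step} $T(t)$ is obtained by applying the third rule to all basis vectors. For $\K=\R$ it acts on functions on $TM$. In flat space with $\varphi=0$, the step $S(t,e)$ translates $x$ by $\sqrt{2t}\,V(e)$ and leaves $V$ unchanged.

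\subsection{Main results}

\begin{theorem}[UMD-valued estimate]\label{main}
Assume $\Ric_\varphi\ge0$. Let $E$ be a UMD space and $1<p<\infty$. There is a constant $C$, depending only on $p$ and $\beta$, such that $R$ extends to an operator from $L^p(\mu;E)$ to $L^p(\nu;E)$ of norm at most $C$, and
\begin{equation}\label{equiv}
C^{-1}\|(-\Delta_\varphi)^{1/2}f\|_{L^p(\mu;E)}\le\|df\|_{L^p(\nu;E)}\le C\|(-\Delta_\varphi)^{1/2}f\|_{L^p(\mu;E)}
\end{equation}
for all $f\in C_c^\infty(M)\otimes E$.
\end{theorem}

The case $M=\R$, $\varphi=0$ shows that the UMD property is necessary. The theorem applies, with one constant, to all measures $e^{-\varphi}dx$ on all $\R^n$ with $\varphi$ smooth and convex. We do not try to optimise the dependence on $p$ and $\beta$. For operator-valued functions the result takes the following form.

\begin{theorem}[Operator-valued estimate]\label{nc}
Assume $\Ric_\varphi\ge0$. Let $\mathcal N$ be a semifinite von Neumann algebra, $1<p<\infty$ and $2\le r<\infty$. For $f\in C_c^\infty(M)\otimes L^r(\mathcal N)$,
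\[
\|(-\Delta_\varphi)^{1/2}f\|\simeq\Big\|\Big(\sum_i(\partial_if)^*\partial_if\Big)^{1/2}\Big\|+\Big\|\Big(\sum_i\partial_if(\partial_if)^*\Big)^{1/2}\Big\| .
\]
The norms are those of $L^p(\mu;L^r(\mathcal N))$, and the constants depend only on $p$ and $r$.
\end{theorem}

Apart from the relation $dP_t=\vec P_td$, the geometry enters the proof only through the next lemma. We write $\E_z$ for the average over the Gaussian vector $V(z)$.

\begin{lemma}[Calculus of steps]\label{steps}
\leavevmode
\begin{enumerate}[(i)]
\item $S(t,e)$ is a Markov operator that preserves $\nu_\K$, and $S(t,e)^*=S(t,-e)$. It commutes with $\E_z$ if $z\perp e$. The operators $T(t)$ form a self-adjoint Markov semigroup, and $T(t)\E_z=\E_zS(t,z)\E_z$ for unit vectors $z$. On $TM$, the operator $T(t)$ equals $P_t$ in degree $0$ and $\vec P_t$ in degree $1$.
\item Let $e_1,e_2$ be orthonormal, $t=t_1+t_2$ and $\sqrt t\,e=\sqrt{t_1}\,e_1+\sqrt{t_2}\,e_2$. If $z\perp e$ is a unit vector in the span of $e_1,e_2$, then
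\[
\E_zS(t_1,e_1)S(t_2,e_2)\E_z=S(t,e)\E_z .
\]
\item For square integrable $f$ and $\omega$ of degrees $0$ and $1$, $\langle S(t,e)f,\omega^e\rangle=\sqrt{2t}\,\langle dP_tf,\omega\rangle$. If $f$ is in the domain of $\Delta_\varphi$, then
\[
\|S(t,e)f-P_tf-\sqrt{2t}\,(dP_tf)^e\|_2\le\sqrt2\,t\,\|\Delta_\varphi f\|_2 .
\]
\item If $\omega$ is square integrable of degree $1$, then $S(t,e)\omega^e\to\omega^e$ in $L^2$ as $t\to0$.
\end{enumerate}
\end{lemma}

By (i) we may enlarge $\K$ whenever we wish. We call a unit vector \emph{fresh} if it is orthogonal to all vectors already in use. In the pairings below, a free step is the same as a step in a fresh direction.

A \emph{word} is a product $W=S(t_1,e_1)\cdots S(t_r,e_r)$. It has \emph{size at most $D$}, where $D\ge1$, if
\begin{equation}\label{size}
r\le D,\qquad \max_jt_j\le D,\qquad \Big|\sum_ja_je_j\Big|^2\ge D^{-2}\sum_ja_j^2\quad\text{for all real }a_j .
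\end{equation}
Fix an integer $N$. For $s>0$ and $1\le k\le N$ put $s_k=2^ks$, and let $W_k$ be the word $W$ with all durations multiplied by $s_k$.

For a family $F=(F_k)$ of $E$-valued functions on $TM$, write $\|F\|=\|\sum\eps_kF_k\|_p$. We call $F$ a \emph{test family at scale $s$} if
\[
F_k=T(s_k)F_k^0,\qquad \|F^0\|\le1,
\]
where the $F_k^0\in(L^2\cap L^p)\otimes E$ all have degree $0$ or all have degree $1$. Test families $H=(H_k)$ with values in $E^*$ are defined in the same way, with $p'$. For two test families at the same scale and a unit vector $u$, we set
\[
B(W)=B^u(W)=\sum_{k=1}^N\langle W_kF_k^u,H_k^u\rangle .
\]
\emph{If $F$ and $H$ have the same degree, we require $u$ to be orthogonal to all directions of the word.} If their degrees differ, $u$ is unrestricted. In that case $B^u(W)$ makes sense for every $u\in\K$ and is linear in $u$. By Lemma \ref{steps}(i), it vanishes when $u$ is orthogonal to all directions.

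\begin{theorem}[Estimate for words]\label{words}
If $W$ has size at most $D$, then $|B(W)|\lesssim D^3$.
\end{theorem}

Theorem \ref{main} needs only a word with one step. Longer words appear because the class has to contain the error terms of its own estimate.

\section{Directed steps and words}

This section contains the proofs of Lemma \ref{steps} and Theorem \ref{words}.

\begin{proof}[Proof of Lemma \ref{steps}]
(i) With an independent Brownian motion $w'$, we can realise $V(e)$ as
\[
\frac1{\sqrt t}\int_0^t\Gamma_r^*\,/\!/_r\,dw_r+\frac1{\sqrt t}\int_0^t(1-\Gamma_r^*\Gamma_r)^{1/2}dw'_r .
\]
By L\'evy's theorem this vector is standard Gaussian given $x$. Given $x$, the other vectors $V(z)$ are standard Gaussian and independent of the path and of $V(e)$. So $(x,V)$ has distribution $\nu_\K$. Reversing the path exchanges $(x,V)$ with $(x',V')$ and $e$ with $-e$. This gives the invariance of $\nu_\K$ and the formula for the adjoint.

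If $z\perp e$, then both $S(t,e)$ and its adjoint preserve the functions that do not depend on $V(z)$. Hence $S(t,e)$ commutes with $\E_z$. The statements on $T(t)$ follow from its definition, the multiplicativity of $\Gamma$, the relation $\bar\Gamma_t=\Gamma_t^*$ and (\ref{classical}).

(ii) Perform the two steps in turn, passing through $(x,V)$, $(x_1,V_1)$ and $(x',V')$. Given $x_1$, the vector $V_1(e_2)$ is standard Gaussian and independent of the first path and of the components orthogonal to $e_2$. Hence the two paths concatenate to a path of the diffusion. Mark their functionals by $(1)$ and $(2)$. Then $\Gamma_t=\Gamma^{(2)}\Gamma^{(1)}$ and
\[
\sqrt t\,\xi_t=\sqrt{t_1}\,\xi^{(1)}+\sqrt{t_2}\,\Gamma^{(1)*}\xi^{(2)},\qquad t\,\Sigma_t=t_1\Sigma^{(1)}+t_2\Gamma^{(1)*}\Sigma^{(2)}\Gamma^{(1)} .
\]
Given both paths, the four vectors $V(e_1),V(e_2),V'(e_1),V'(e_2)$ are independent and Gaussian. The first has mean $\xi^{(1)}$ and covariance $1-\Sigma^{(1)}$. The second is $\Gamma^{(1)*}V_1(e_2)$ plus an independent centred Gaussian vector of covariance $1-\Gamma^{(1)*}\Gamma^{(1)}$. So it has mean $\Gamma^{(1)*}\xi^{(2)}$ and covariance $1-\Gamma^{(1)*}\Sigma^{(2)}\Gamma^{(1)}$.

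Therefore $V(e)$ has mean $\xi_t$ and covariance $1-\Sigma_t$. The same computation on the reversed path applies to $V'(e)$. The components orthogonal to $e_1$ and $e_2$ have correlation $\Gamma^{(2)}\Gamma^{(1)}$. This is the definition of $S(t,e)$.

(iii) The first formula follows from (\ref{classical}) by density. Write $\eta=V(e)$. The formula shows that $P_tf(X_0)+\sqrt{2t}\,dP_tf(X_0,\eta)$ is the orthogonal projection of $f(X_t)$ onto the functions of $(X_0,\eta)$ that are affine in $\eta$. Thus
\begin{align*}
\|f(X_t)-P_tf(X_0)-\sqrt{2t}\,dP_tf(X_0,\eta)\|_2^2&=\|f\|_2^2-\|P_tf\|_2^2-2t\|dP_tf\|_2^2\\
&\le2t^2\|\Delta_\varphi f\|_2^2,
\end{align*}
by the spectral theorem and $1-e^{-y}-ye^{-y}\le y^2/2$. Now condition on $(X_0,\eta)$.

(iv) We compare the forward and backward expansions, in the spirit of \cite{LZ}. Let $f\in C_c^\infty(M)$ and $\eta'=V'(e)$. The last estimate, applied to the path and to its reversal, gives in $L^2$
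\[
f(X_t)-f(X_0)=\sqrt{2t}\,df(X_0,\eta)+o(\sqrt t)=\sqrt{2t}\,df(X_t,\eta')+o(\sqrt t).
\]
So $\omega(X_t,\eta')-\omega(X_0,\eta)\to0$ in $L^2$ for $\omega=df$. The same holds for $\omega=\chi\,df$ with $\chi\in C_c^\infty(M)$, since $\chi(X_t)-\chi(X_0)\to0$ in $L^4$. These forms span a dense subspace, and $S(t,e)$ is a contraction.
\end{proof}

We shall need four simple estimates. The first three rest on Rota's representation of a symmetric semigroup, used as in \cite{St70}; see \cite{Hy,vN} for related vector-valued results. Let $O_\rho\Phi(y)=\E\,\Phi(\rho y+\sqrt{1-\rho^2}\,G)$ be the Mehler operator on a finite dimensional Gauss space, $0\le\rho\le1$.

\begin{lemma}\label{simple}
Let $t_k\ge0$ and $0\le\sigma_k\le\sigma\le1$. For any family $(F_k)$ and any function $f$ in $L^p(\nu;E)$, and any $\Phi$ of Gaussian mean zero,
\begin{align}
\|(T(t_k)F_k)_k\|&\lesssim\|F\|,\label{Rb}\\
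\|((T(\sigma_ks_k)-1)T(s_k/2)F_k)_k\|&\lesssim\sigma^{1/q}\|F\|,\label{Hol}\\
\|((T(s_k)-T(2s_k))f)_k\|&\lesssim\|f\|_p,\label{LP}\\
\|O_\rho\Phi\|_p&\lesssim\rho\,\|\Phi\|_p .\label{Meh}
\end{align}
\end{lemma}

\begin{proof}
Let $Z_t$ be the stationary Markov process on $TM$ with semigroup $T$, and let $\mathcal E_t$ be the conditional expectation given $(Z_r)_{r\ge t}$. By symmetry, $T(2t)f(Z_0)=\E(\mathcal E_t[f(Z_0)]\,|\,Z_0)$. So (\ref{Rb}) follows from (U1), and (\ref{LP}) from the definition of $\beta$.

In (\ref{Hol}) we may assume $0<\sigma\le1/4$. For $0\le i<\lfloor1/(4\sigma)\rfloor$ put
\[
h_i=\sum_k\eps_k\,(T(\sigma_ks_k)-1)\,T\big((\tfrac14+i\sigma)s_k\big)F_k .
\]
The time intervals that occur here do not overlap. Hence every sum $\sum_i\pm h_i$ is a conditional expectation of a martingale transform of $\sum_k\eps_k(\mathcal E_{s_k/8}-\mathcal E_{s_k/4})[F_k(Z_0)]$. By (U1) its norm is $\lesssim\|F\|$. By (U4), some $i$ satisfies $\|h_i\|_p\lesssim\sigma^{1/q}\|F\|$. Now apply (\ref{Rb}) with $t_k=(\frac14-i\sigma)s_k$.

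In (\ref{Meh}) we may assume $\rho\le1/2$. The Maurey--Pisier inequality \cite{Pi86} states that $\|\Psi-\E\Psi\|_p\le\frac\pi2\|\partial_{G'}\Psi(G)\|_p$ in any Banach space, for independent standard Gaussian vectors $G,G'$. Apply it to $\Psi=O_\rho\Phi$, and use (U3) with the identity
\[
\partial_vO_\rho\Phi(y)=\frac{\rho}{\sqrt{1-\rho^2}}\,\E\big[\Phi(\rho y+\sqrt{1-\rho^2}\,G)\,(G\cdot v)\big].\qedhere
\]
\end{proof}

By (\ref{Rb}) and the contraction principle, a test family remains a bounded multiple of a test family if we apply further operators $T(t_k)$, replace some $F_k$ by zero, or pass from the scale $s$ to $s/2$. The last operation at most doubles the size of a word. We use these remarks freely.

We prove Theorem \ref{words} together with a second estimate, which says that a short last step that is weakly correlated with the others is almost free. Let $W$ have directions $e_j$. Call $WS(\delta,e)$ \emph{$(D,\rho)$-admissible} if it has size at most $D$ and
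\[
e\perp u,\qquad |e\cdot e_j|\le\rho\ \text{ for all }j,\qquad 0<\delta\le\rho\le1 .
\]
With $M$, $E$, $p$ and $N$ fixed, let $\Lambda$ be the least constant such that, for all scales, test families and permitted unit vectors $u$,
\begin{align}
|B(W)|&\le\Lambda D^3&&\text{if $W$ has size at most $D$},\label{L1}\\
|B(WS(\delta,e))-B(WT(\delta))|&\le\Lambda D^3\rho\,\delta^c&&\text{if $WS(\delta,e)$ is $(D,\rho)$-admissible},\label{L2}
\end{align}
and such that (\ref{L2}) also holds with the step $S(\delta,e)$ at the left end of the word. Taking adjoints exchanges the two ends and exchanges $(F,E,p)$ with $(H,E^*,p')$. So we only ever need to discuss the right end. Our aim is $\Lambda\lesssim1$.

When proving bounds for the left sides of (\ref{L1}) and (\ref{L2}), we may assume that
\begin{equation}\label{angle}
|y\cdot u|\le|y|/\sqrt2\quad\text{for all $y$ in the span of the directions.}
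\end{equation}
For equal degrees this is automatic. For different degrees, replace $u$ by $(u+z)/\sqrt2$ with $z$ fresh, which divides $B$ by $\sqrt2$.

Let $\widehat W_k$ be the Markov operator on $TM$ defined by $(\widehat W_kf)^u=\E(W_kf^u\,|\,x,V(u))$. Fix $m\ge1$ and a residue class $J\subset\{1,\dots,N\}$ modulo $m$. Given Markov operators $Q_k$ on $TM$, we write
\[
U_k=Q_{k-m}Q_{k-2m}\cdots,
\]
where the product runs over the indices $\ge1$. Separating the scales in this way is a device of Bourgain's translation lemma \cite{Bo86}. The next lemma proves (\ref{L1}) and (\ref{L2}) with the factors $U_k$ inserted.

\begin{lemma}[Martingale estimate]\label{chain}
Assume (\ref{angle}).
\begin{enumerate}[(a)]
\item For $Q_k=\frac12(1+\widehat W_k^*)$,
\[
\Big|\sum_{k\in J}\langle W_k(U_kF_k)^u,(U_kH_k)^u\rangle\Big|\lesssim1 .
\]
\item Let $WS(\delta,e)$ be $(D,\rho)$-admissible and $L=\lfloor\delta^{-1/2}\rfloor$. For $1\le l\le L$ put
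\begin{gather*}
\mathcal D_{k,l}=\big(S(\delta s_k,e)-T(\delta s_k)\big)T((L-l)\delta s_k),\qquad F_{k,l}=T\big((1-(L-l)\delta)s_k\big)F_k^0,\\
Q_k=\frac12T(L\delta s_k)+\frac1{2L}\sum_{l=1}^LT((l-1)\delta s_k)\widehat W_k^* .
\end{gather*}
Then
\[
\Big|\frac1L\sum_{l=1}^L\sum_{k\in J}\langle W_k\mathcal D_{k,l}(U_kF_{k,l})^u,(U_kH_k)^u\rangle\Big|\lesssim D^2\rho\,\delta^{2c}.
\]
\end{enumerate}
\end{lemma}

Note that $(L-l)\delta\le\sqrt\delta-\delta\le1/4$. If every $U_k$ is replaced by the identity, the two sums become the parts of the left sides of (\ref{L1}) and (\ref{L2}) with $k\in J$.

\begin{proof}
We build a Markov chain $Y_k$ on $TM$, with $k$ decreasing through $J$. It starts from $\nu$, and its transition from $Y_k$ to $Y_{k-m}$ is $Q_k$. Its state $Y_*$ after the last transition has distribution $\nu$, and $\E(f(Y_*)\,|\,Y_{k-m})=U_kf(Y_{k-m})$.

(a) At stage $k$ toss a fair coin. On heads stay at $Y_k$, and on tails move by $\widehat W_k^*$. Given the past up to $Y_k$, the variables $2\cdot1_{\rm heads}F_k(Y_*)$ and $2\cdot1_{\rm tails}H_k(Y_*)$ have conditional expectations $U_kF_k(Y_k)$ and $\widehat W_k^*U_kH_k(Y_k)$. By (U1) and the contraction principle,
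\[
\Big\|\sum\eps_kU_kF_k(Y_k)\Big\|_p\lesssim1,\qquad\Big\|\sum\eps_k\widehat W_k^*U_kH_k(Y_k)\Big\|_{p'}\lesssim1 .
\]
The pairing of these two sums is the sum in (a).

(b) \textbf{Part 1: the correlation.} Write the projection of $e$ onto the span of $u$ and the $e_j$ as $\rho_1e'$, with $|e'|=1$. Since $e\perp u$, we have $e'\perp u$. For $y$ in the span of the $e_j$ and $a\in\R$, (\ref{size}) and (\ref{angle}) give
\[
|e\cdot(y+au)|=|e\cdot y|\le\rho D^{3/2}|y|\le\sqrt2\,\rho D^{3/2}|y+au| .
\]
So $\rho_1\lesssim D^2\rho$.

For any $f$ on $TM$, the function $\mathcal D_{k,l}(U_kf)^u$ depends only on $Z=(x,V(u))$ and $\eta=V(e)$. Call it $\Xi_{k,l}[f](Z,\eta)$. It has mean zero in $\eta$. The function $W_k^*(U_kH_k)^u$ depends only on $x$ and on the restriction of $V$ to the span of $u$ and the $e_j$. If $\rho_1=0$, the sum in (b) therefore vanishes. Otherwise, let $\Theta_k(Z,\eta)$ be the conditional expectation of $W_k^*(U_kH_k)^u$ given $(x,V(u))=Z$ and $V(e')=\eta$. Then
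\begin{equation}\label{pairing}
\langle W_k\mathcal D_{k,l}(U_kf)^u,(U_kH_k)^u\rangle=\langle O_{\rho_1}\Xi_{k,l}[f],\Theta_k\rangle,
\end{equation}
where $O_{\rho_1}$ acts in the variable $\eta$.

\textbf{Part 2: the chain.} At stage $k$, start from $Z^k_0=Y_k$ and make $L$ free steps of duration $\delta s_k$, recording their noises. That is, draw a standard Gaussian tangent vector $\eta^k_l$ at the base point of $Z^k_{l-1}$, and obtain $Z^k_l$ by the step $S(\delta s_k,e)$ with $V(e)=\eta_l^k$. Draw $l_k$ uniformly from $\{1,\dots,L\}$. Let $\omega_k$ denote all these data.

Then toss a fair coin. On heads put $Y_{k-m}=Z^k_L$. On tails move by $W_k^*$, starting from $(x,V(u))=Z^k_{l_k-1}$ and $V(e')=\eta^k_{l_k}$, with new Gaussian vectors for the remaining components. In that case $Y_{k-m}$ is the final value of $(x,V(u))$. The transition from $Y_k$ to $Y_{k-m}$ is $Q_k$.

We argue as in (a), now conditioning on the earlier stages and on $\omega_k$. For every family $f=(f_k)$ we obtain
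\begin{equation}\label{two}
\Big\|\sum_k\eps_kU_kf_k(Z_L^k)\Big\|_p\lesssim\|f\|,\qquad\Big\|\sum_k\eps_k\Theta_k(Z^k_{l_k-1},\eta^k_{l_k})\Big\|_{p'}\lesssim1 .
\end{equation}
Keep the $Y_k$, and replace each $\omega_k$ by a new sample from its law given $Y_k$. Take the new samples conditionally independent of each other and of the chain. The terms in (\ref{two}) are martingale differences, and their conditional laws do not change. By (U2), (\ref{two}) remains true. From now on $Z^k_l,\eta^k_l,l_k$ denote the new samples. The $l_k$ are now independent of each other and of everything else.

\textbf{Part 3: the gain in $\delta$.} Given all the $Y_k$, the variable $\Xi_{k,l}[f_k](Z^k_{l-1},\eta^k_l)$ is the increment of the martingale closed by $U_kf_k(Z^k_L)$ when $\eta^k_l$ is revealed. Read the index $l$ modulo $L$ and put
\[
h_a[f]=\sum_k\eps_k\,\Xi_{k,l_k+a}[f_k](Z^k_{l_k+a-1},\eta^k_{l_k+a}),\qquad 0\le a<L .
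\]
Given the $l_k$ and the signs, each $h_a[f]$ and each sum $\sum_a\pm h_a[f]$ is a martingale transform of the first sum in (\ref{two}). So its norm is $\lesssim\|f\|$. The $h_a[F]$ all have the same distribution, and (U4) gives $\|h_0[F]\|_p\lesssim L^{-1/q}\lesssim\delta^{2c}$.

For fixed values of the $l_k$, the family $(F_{k,l_k}-F_k)_k$ has norm $\lesssim\delta^{2c}$, by (\ref{Hol}) with $\sigma=\sqrt\delta$ and (\ref{Rb}). Applying the bound for $h_0$ to this family as well, we find that
\[
\Phi=\sum_k\eps_k\,\Xi_{k,l_k}[F_{k,l_k}](Z^k_{l_k-1},\eta^k_{l_k})\qquad\text{satisfies}\qquad\|\Phi\|_p\lesssim\delta^{2c}.
\]

\textbf{Part 4: the gain in $\rho$.} Given the signs, the $l_k$ and the $Z^k_{l_k-1}$, the vectors $\eta^k_{l_k}$ are independent standard Gaussian, and $\Phi$ has mean zero. Let $O_{\rho_1}$ act on all these vectors at once. By (\ref{Meh}), $\|O_{\rho_1}\Phi\|_p\lesssim D^2\rho\,\delta^{2c}$. Given $l_k$, the point $Z^k_{l_k-1}$ has distribution $\nu$. So by (\ref{pairing}), the sum in (b) is the pairing of $O_{\rho_1}\Phi$ with the second sum in (\ref{two}). H\"older's inequality concludes the proof.
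\end{proof}

For $m=N$ all $U_k$ are the identity. Lemma \ref{chain} then gives $\Lambda\lesssim N$, so that $\Lambda$ is finite.

The constant $\Lambda$ also controls gradients. Take $W=S(1,e)$ and $u=e$, with $F^0=(f_k)$ of degree $0$ and $H^0=(\omega_k)$ of degree $1$. By Lemma \ref{steps}(iii) and $dP_t=\vec P_td$,
\begin{equation}\label{onestep}
B(W)=\sum_k\sqrt{2s_k}\,\langle dP_{3s_k}f_k,\omega_k\rangle .
\end{equation}
By (U3), the norm of a family of a given degree can be computed, up to a constant, by testing against families of that degree. Since the scale is arbitrary, (\ref{L1}) yields
\begin{equation}\label{grad}
\|(\sqrt{s_k}\,dP_{s_k/2}f_k)_k\|\lesssim\Lambda\|f\|,\qquad\|(\sqrt{s_k}\,(dP_{s_k/2})^*\omega_k)_k\|\lesssim\Lambda\|\omega\| .
\end{equation}
By symmetry, both bounds hold for $(E,p)$ and for $(E^*,p')$.

To remove the factors $U_k$ we must delete short steps whose direction need not be orthogonal to $u$.

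\begin{lemma}[Deleting a step]\label{delete}
If $WS(t,e)$ has size at most $D$ and $t\le1$, then
\[
|B(WS(t,e))-B(W)|\lesssim(1+\Lambda)^2D^4t^c .
\]
The same holds for a step at the left end.
\end{lemma}

\begin{proof}
\textbf{Part 1: reduction.} By (\ref{Hol}), the family $((T(ts_k)-1)F_k)_k$ is a multiple $\lesssim t^{1/q}$ of a test family at scale $s/2$. So (\ref{L1}) gives $|B(WT(t))-B(W)|\lesssim\Lambda D^3t^{1/q}$. It remains to compare $B(WS(t,e))$ with $B(WT(t))$. If $e\perp u$, this is (\ref{L2}) with $\rho=1$.

Otherwise the degrees differ and $B^u$ is linear in $u$. By (\ref{size}) there is a vector $e^*$, orthogonal to the directions of $W$, with $e^*\cdot e=1$ and $|e^*|\le D$. Write $u=u'+(u\cdot e)e^*$. Then $u'\perp e$ and $|u'|\le2D$, so the contribution of $u'$ is $\lesssim\Lambda D^4t^c$ by (\ref{L2}). Moreover $B^{e^*}(WT(t))=0$. We are left with
\[
A=B^{e^*}(WS(t,e)).
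\]

\textbf{Part 2: dyadic splitting of the step.} Adjoin to $\K$, orthogonally, the functions of mean zero in $L^2[0,1)$, and identify $e$ with the constant function $1$. Only finitely many of these vectors are used at a time. For an interval $I$ put
\[
e_I=|I|^{-1/2}1_I,\qquad u_I=e_I+|I|^{1/2}(e^*-e).
\]
We have $e_I\cdot y=|I|^{1/2}e\cdot y$ for $y\in\K$. Hence $e^*-e$ is orthogonal to every $e_I$. It follows that $u_I\cdot e_I=1$ and $|u_I|\le D$. It also follows that $u_I$ is orthogonal to the directions of $W$, and to $e_{I'}$ whenever $I'$ is disjoint from $I$.

For a dyadic interval $I=[a,b)\subset[0,1)$ define
\[
W^I=WS\big(t(1-b),e_{[b,1)}\big),\qquad A(I)=B^{u_I}\big(W^IS(t|I|,e_I)\,T(ta)\big),
\]
where steps of duration zero are omitted. Then $A([0,1))=A$. Let $I_-$ and $I_+$ be the left and right halves of $I$, and let $\delta=t|I|/2$. By Lemma \ref{steps}(ii), we may replace $S(t|I|,e_I)$ in $A(I)$ by $S(\delta,e_{I_+})S(\delta,e_{I_-})$. Then we expand $u_I=(u_{I_-}+u_{I_+})/\sqrt2$.

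In the term with $u_{I_-}$, Lemma \ref{steps}(ii) merges the steps on $I_+$ and on $[b,1)$. The result is $A(I_-)$.

The term with $u_{I_+}$ becomes $A(I_+)$ when $S(\delta,e_{I_-})$ is replaced by $T(\delta)$. We estimate the cost by (\ref{L2}), absorbing $T(ta)$ into $F$. The direction $e_{I_-}$ is orthogonal to $u_{I_+}$, and its inner products with the other directions are at most $\rho=|I_-|^{1/2}\ge\delta$ in absolute value. The word has size at most $D+2$, since for $h\in L^2[0,1)$ with mean $\bar h$,
\[
\Big|\sum a_je_j+h\Big|^2=\Big|\sum a_je_j+\bar he\Big|^2+|h-\bar he|^2\ge D^{-2}\Big(\sum a_j^2+|h|^2\Big).
\]
We conclude that
\[
\Big||I|^{1/2}A(I)-|I_-|^{1/2}A(I_-)-|I_+|^{1/2}A(I_+)\Big|\lesssim\Lambda D^4t^c|I|^{1+c}.
\]
These errors are summable over all dyadic intervals. So for every $j\ge0$,
\begin{equation}\label{whitney}
|A|\lesssim\Lambda D^4t^c+\sum_{|I|=2^{-j}}|I|^{1/2}|A(I)| .
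\end{equation}

\textbf{Part 3: very short intervals.} We claim that
\begin{equation}\label{short}
|A(I)|\lesssim\Lambda^2D^3(t|I|)^{1/2}+o(|I|^{1/2})\qquad\text{as }|I|\to0,
\end{equation}
uniformly in the position of $I$. Letting $j\to\infty$ in (\ref{whitney}) then proves the lemma. The term $o(\cdot)$ may depend on all the data. The test families take values in finite dimensional subspaces, so it suffices to estimate the remainders in $L^2$, where words are contractions.

Put $\tau_k=t|I|s_k$ and $z=u_I/|u_I|$. All directions of $W^I$ are orthogonal to $z$, so $W^I_k$ commutes with $\E_z$. Also $e_I\cdot z=1/|u_I|$.

Suppose first that $F$ has degree $0$, and let $f_k=T(tas_k)F_k$. By Lemma \ref{steps}(iii),
\[
S(\tau_k,e_I)f_k=P_{\tau_k}f_k+\sqrt{2\tau_k}\,(dP_{\tau_k}f_k)^{e_I}+O(|I|).
\]
Since $H_k^{u_I}=|u_I|H_k^z$ is linear in $V(z)$, functions that do not depend on $V(z)$ contribute nothing to $A(I)$. Therefore
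\[
A(I)=\sqrt{2t|I|}\,\sum_k\langle W^I_k\widetilde F_k^z,H_k^z\rangle+O(|I|),\qquad\widetilde F_k=\vec P_{(1/2+tb)s_k}\sqrt{s_k}\,dP_{s_k/2}F^0_k .
\]
By (\ref{grad}), $\widetilde F$ is a multiple $\lesssim\Lambda$ of a test family at scale $s/2$. It has the same degree as $H$, and $z$ is orthogonal to all directions. So (\ref{L1}) applies and gives (\ref{short}).

Suppose now that $F$ has degree $1$, and let $\omega_k=T(tas_k)F_k$. Write
\[
S(\tau_k,e_I)\omega_k^{e_I}=h_k(x)+(\vec P_{\tau_k}\omega_k)^{e_I}+r_k(x,V(e_I)),
\]
where $r_k$ has mean zero in its second variable. By Lemma \ref{steps}(i) and (iii), $h_k=-\sqrt{2\tau_k}\,(dP_{\tau_k})^*\omega_k$. By Lemma \ref{steps}(iv), $\|r_k\|_2\to0$. This is uniform in $a$, because $\omega_k$ ranges over a compact subset of $L^2$. Since $u_I-e_I\perp e_I$, we get
\[
S(\tau_k,e_I)\omega_k^{u_I}=h_k+(\vec P_{\tau_k}\omega_k)^{u_I}+r_k .
\]
Now $H$ has degree $0$, so we may apply $\E_z$ to this function without changing $A(I)$. The middle term disappears. On $r_k$, the operator $\E_z$ acts as a Mehler operator with parameter $(1-|u_I|^{-2})^{1/2}\le D|I|^{1/2}$. So $\|\E_zr_k\|_2=o(|I|^{1/2})$. Finally,
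\[
h_k=-\sqrt{2t|I|}\;P_{(1/2+tb)s_k}\sqrt{s_k}\,(dP_{s_k/2})^*F^0_k .
\]
Again (\ref{grad}) and (\ref{L1}) give (\ref{short}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{words}]
Let $\mathcal B$ be the left side of (\ref{L1}) or of (\ref{L2}), and assume (\ref{angle}). In the first case put $\rho=\delta=1$. Take $m$ with $2^m\ge2D$ and fix a residue class $J$. Let $\mathcal B_i$ be the corresponding sum in Lemma \ref{chain}, with each $U_k$ cut off after its first $i$ factors. Then $\mathcal B_0$ is the part of the original sum with $k\in J$. For large $i$, Lemma \ref{chain} gives $|\mathcal B_i|\lesssim D^2\rho\,\delta^{2c}$.

Only the indices $k>im$ contribute to $\mathcal B_i-\mathcal B_{i-1}$. For these $k$, the operator between the test families in $\mathcal B_i$ is
\begin{equation}\label{long}
Q_{k-im}^*\cdots Q_{k-m}^*\;\widehat C_k\;Q_{k-m}\cdots Q_{k-im}.
\end{equation}
Here $C=W$ in case (a). In case (b) we average over $l$ the difference of the two expressions with $C=WS(\delta,e)T((L-l)\delta)$ and $C=WT((L-l+1)\delta)$.

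Expand each $Q$ according to its definition. Then (\ref{long}) is an average of products of $2i+1$ blocks, each of the form $\widehat{W'}$ for a word $W'$ with at most $D+1$ steps. Give each block its own copy of $u^\perp$. Take these copies mutually orthogonal, and keep $u$ common to all blocks. By Lemma \ref{steps}(i), averaging over one copy commutes with the steps of the other blocks. So the product of the blocks gives the same pairing as the concatenated word. This word is the same for all $k$, up to the factor $s_k$ in its durations.

We work at scale $s/2$, where $F$, $H$ and the families $(F_{k,l})_k$ are bounded multiples of test families. The concatenated word has at most $(2i+1)(D+1)$ steps, of durations at most $2D$. Projecting onto the copies of $u^\perp$ and using (\ref{angle}), we see that it satisfies the last condition in (\ref{size}) with $\sqrt2D$. So its size is $\lesssim iD$. If $u$ was orthogonal to all directions, it still is.

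We pass from $\mathcal B_i$ to $\mathcal B_{i-1}$ by deleting the two outer blocks, one step at a time, starting from the ends. There are at most $2(D+1)$ such steps, of durations at most $2D\,2^{-im}\le1$. By Lemma \ref{delete},
\[
|\mathcal B_i-\mathcal B_{i-1}|\lesssim(1+\Lambda)^2D^6\,i^4\,2^{-cim}.
\]
Summing over $i$ and over the $m$ residue classes gives
\[
\mathcal B\lesssim m\big(D^2\rho\,\delta^{2c}+(1+\Lambda)^2D^6\,2^{-cm}\big).
\]
Since $\Lambda$ is finite, we may choose
\[
m=\big\lceil c^{-1}\log_2\big((2+\Lambda)^2D^6\delta^{-2}\big)\big\rceil .
\]
The second term in the bracket is then at most $\delta^2\le\rho\,\delta^{2c}$, and $m\lesssim D\,\delta^{-c}\log(2+\Lambda)$. Hence $\mathcal B\lesssim\log(2+\Lambda)\,D^3\rho\,\delta^c$. By the definition of $\Lambda$,
\[
\Lambda\lesssim\log(2+\Lambda).
\]
So $\Lambda\lesssim1$, independently of $N$ and of the manifold.
\end{proof}

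\section{The Riesz vector}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f\in(L^2\cap L^p)\otimes E$ have degree $0$, and let $\omega\in(L^2\cap L^{p'})\otimes E^*$ have degree $1$. In (\ref{onestep}) take
\[
f_k=(P_{s_k}-P_{2s_k})f,\qquad\omega_k=(\vec P_{s_k}-\vec P_{2s_k})\omega .
\]
Put $\psi(y)=\sqrt{2y}\,e^{-3y}(e^{-y}-e^{-2y})^2$. Since $dP_t=\vec P_td$, Theorem \ref{words} and (\ref{LP}) give
\[
\Big|\sum_{k=1}^N\langle R\,\psi(-2^ks\Delta_\varphi)f,\omega\rangle\Big|\lesssim\|f\|_{L^p(\mu;E)}\|\omega\|_{L^{p'}(\nu;E^*)} .
\]
Integrate over $s\in[\sigma,2\sigma]$ against $ds/s$. The sum becomes an integral over $[2\sigma,2^{N+1}\sigma]$. Let $N\to\infty$ and then $\sigma\to0$. By the spectral theorem, and because $R$ vanishes on the kernel of $\Delta_\varphi$, this integral tends to $\langle Rf,\omega\rangle\int_0^\infty\psi(y)\,dy/y$. Thus
\[
|\langle Rf,\omega\rangle|\lesssim\|f\|_{L^p(\mu;E)}\|\omega\|_{L^{p'}(\nu;E^*)} .
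\]
By (U3), applied in each fibre, functions of degree $1$ suffice to compute the norm of $Rf$ up to a constant. So $R$ is bounded, and it extends by density.

Now let $f\in C_c^\infty(M)\otimes E$. The function
\[
(-\Delta_\varphi)^{1/2}f=\frac1{2\sqrt\pi}\int_0^\infty(f-P_tf)\,t^{-3/2}dt
\]
belongs to $(L^2\cap L^p)\otimes E$, and $R$ maps it to $df$. This is the upper bound in (\ref{equiv}). For $h\in(L^2\cap L^{p'})\otimes E^*$ we have $\langle(-\Delta_\varphi)^{1/2}f,h\rangle=\langle df,Rh\rangle$. The bound for $R$ on $L^{p'}(\mu;E^*)$ then gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nc}]
The space $L^r(\mathcal N)$ is UMD, with $\beta$ bounded in terms of $p$ and $r$. For $r\ge2$, the noncommutative Khintchine inequality of Lust-Piquard states that
\[
\Big(\E\Big\|\sum_ig_ix_i\Big\|_r^p\Big)^{1/p}\simeq\Big\|\Big(\sum_ix_i^*x_i\Big)^{1/2}\Big\|_r+\Big\|\Big(\sum_ix_ix_i^*\Big)^{1/2}\Big\|_r ,
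\]
with constants depending only on $p$ and $r$. See \cite{PX} for both facts. Apply this with $x_i=\partial_if(x)$ at each point, and use (\ref{equiv}).
\end{proof}

\end{document}
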